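\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\id}{{\rm id}}
\newcommand{\Hd}{H_{\rm def}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Ad}{{\rm Ad}\,}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\pt}[1]{\par\smallskip\noindent #1}

\begin{document}

\title{Deformation cohomology and rigidity of\\ locally compact quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We will define a deformation cohomology for multiplicative unitaries and use it to find the quantum groups that lie close, in operator norm, to a given one. Every locally compact group turns out to be rigid. For an arbitrary cocycle bicrossed product of groups $G_1,G_2\subseteq G$, we will determine all nearby multiplicative unitaries. They are again bicrossed products and are classified by the third bounded cohomology of $G$ relative to $G_1$ and $G_2$. In particular, hyperbolic volume gives a norm continuous path of pairwise non-isomorphic amenable quantum groups.
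\end{abstract}

\noindent{\small 2020 Mathematics Subject Classification: Primary: 46L67; Secondary: 22D35, 22E41}

\section*{0\hspace{0.25in}Introduction}

Cohomology has two classical uses in the theory of operator algebras: it detects amenability and it controls small perturbations. In \cite{Ng}, Ng listed four approaches to a cohomology theory for Hopf $C^*$-algebras and Hopf von Neumann algebras, and developed those that lead to amenability. The first approach on his list, an analogue of the deformation cohomology of Hopf algebras (see \cite{GS}), was left aside. Its differential mixes the product with the coproduct and is unbounded for the usual tensor products (Ng points out that the extended Haagerup tensor product would allow a definition). In this paper, we will construct a deformation cohomology for locally compact quantum groups and apply it to the question for which such a theory is designed: \emph{which quantum groups lie close to a given one?}

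\medskip

We avoid the unbounded maps by deforming the multiplicative unitary $W$, which encodes the product and the coproduct together. Let us call $W$ \emph{rigid} if every multiplicative unitary close to $W$ in norm is conjugate to $W$ by a unitary close to $1$ (see Definition \ref{rigid}). Finite quantum groups have no deformations, by the work of \c{S}tefan \cite{St} and Blanchard \cite{Bla}. The corresponding property of von Neumann algebras was conjectured by Kadison and Kastler \cite{KK}, proved in the injective case by Christensen \cite{Chr2} and recently announced in general in \cite{OAI}. We know of no earlier rigidity theorem of this kind for infinite quantum groups. Our results are as follows.

\begin{enumerate}
\item The multiplicative unitary of every locally compact group is rigid, with constants that do not depend on the group. The same holds for amenable discrete Kac algebras, and for the duals of both (Corollary \ref{groups}).

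\item Let $W$ come from any cocycle bicrossed product of a matched pair $G_1,G_2\subseteq G$ of second countable locally compact groups. Our main result (Theorem \ref{main}) says that every multiplicative unitary $V$ within an absolute distance of $W$ is again such a bicrossed product. It is determined up to conjugacy by a class in the second deformation cohomology $\Hd^2(W)$, and all small real classes occur. Moreover, $W$ is rigid if and only if $\Hd^2(W)=(0)$. No amenability is assumed, and the existence of an antipode and of Haar weights for $V$ is part of the conclusion.

\item In this situation, continuous bounded cohomology computes $\Hd^2(W)$ through an exact sequence (Theorem \ref{kac})
\[
H_b^2(G)\to H_b^2(G_1)\oplus H_b^2(G_2)\to \Hd^2(W)\to H_b^3(G)\to H_b^3(G_1)\oplus H_b^3(G_2).
\]

\item The Kadison--Kastler principle fails for quantum groups, even amenable ones with amenable duals. For $G=SL_2(\C)$, we obtain a connected component of the space of all multiplicative unitaries which is, up to conjugacy, a single norm continuous curve $(W_t)_{t\in\R}$. The quantum groups with $t\geq0$ are pairwise non-isomorphic (Theorem \ref{volume}).
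\end{enumerate}

Several ingredients are not ours. Our complex is a bounded version of the Davydov--Yetter complex (see \cite{CY} and \cite{Dav1}) of the monoidal category attached in \cite{Dav2} to a solution of the pentagon equation. Multiplying $W$ by a function goes back to \cite[8.24]{BS}. The complex of measurable functions that governs this operation, and its exact sequence, are due to Baaj, Skandalis and Vaes \cite{BSV}, who extended the work of Kac \cite{Kac}. The quantum groups in our classification are therefore those constructed by Vaes and Vainerman \cite{VV}. The new point is that perturbations by arbitrary operators produce nothing else. The passage from cohomology to perturbations follows Johnson \cite{John} and Raeburn and Taylor \cite{RT}. Bounded cohomology plays a similar role for uniform deformations of group representations (see \cite{BOT}).

\medskip

In section 1, we will define the cohomology. In the second section, we will relate it, for any coamenable quantum group, to the natural cohomology of \cite{Ng}. We will also show that in this case small deformations of the multiplicative unitary and of the coproduct give rise to each other. Section three contains the classification theorem. The exact sequence and the examples will be given in the final section. An iteration argument that is needed twice has been placed in the appendix.

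\section{The deformation cohomology of a multiplicative unitary}

In this section, we will attach a cochain complex to an arbitrary multiplicative unitary and explain its relation to rigidity.

\bigskip\noindent
{\bf Notation:} {\em Throughout, $\otimes$ is the tensor product of Hilbert spaces or of von Neumann algebras. $H$ is a Hilbert space, $B=\mathcal{L}(H)$ and $B^n=\mathcal{L}(H^{\otimes n})$, with $B^0=\C$. A multiplicative unitary is a unitary $W\in B^2$ with $W_{12}W_{13}W_{23}=W_{23}W_{12}$. Its conjugate by a unitary $u\in B$ is $W^u=(u\otimes u)^*W(u\otimes u)$.}

\bigskip

Fix a multiplicative unitary $W$ and put $\delta(x)=W^*(1\otimes x)W$ for $x\in B$. For $b>n$, let $U_{n,b}=W_{1b}W_{2b}\cdots W_{nb}$, and let $U_n=U_{n,n+1}$. The pentagon equation gives
\begin{equation}\label{pent}
(\delta\otimes\id)(W)=W_{13}W_{23},\qquad U_{n,b}U_{n,c}=W_{bc}U_{n,b}W_{bc}^*\quad(b\neq c).
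\end{equation}
We define normal unital $*$-homomorphisms $d_0,\dots,d_{n+2}$ from $B^n$ to $B^{n+1}$ as follows. For $1\leq i\leq n$, the map $d_i$ applies $\delta$ to the $i$-th leg, while
\[
d_0(x)=1\otimes x,\qquad d_{n+1}(x)=x\otimes1,\qquad d_{n+2}(x)=U_n^*(x\otimes1)U_n .
\]
The last of these maps will be denoted by $\theta$ in every degree.

\begin{lemma}\label{faces}
$d_jd_i=d_id_{j-1}$ on $B^n$ for $0\leq i<j\leq n+3$.
\end{lemma}
\pf The first identity in (\ref{pent}) shows that $\delta$ is coassociative, which gives the relations with $j\leq n+2$. It remains to prove $\theta d_i=d_i\theta$ on $B^n$ for $i\leq n+2$. For $i=0$, use $U_{n+1}=W_{1,n+2}(1\otimes U_n)$. For $1\leq i\leq n$, use $d_i(U_n)=U_{n+1}$. For $i=n+1$, use $U_{n+1}=U_{n,n+2}W_{n+1,n+2}$. For $i=n+2$, the relation reads $\theta\theta(x)=\theta(x)\otimes1$ and follows from the second identity in (\ref{pent}) with $b=n+1$ and $c=n+2$.

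\begin{definition}
The cohomology of the complex $B^\bullet$ with differential $d=\sum_{i=0}^{n+2}(-1)^id_i$ is called the \emph{deformation cohomology} of $W$ and is denoted by $\Hd^n(W)$.
\end{definition}

The next lemma shows that the self-adjoint part of $\Hd^2(W)$ is the space of first order deformations of $W$ modulo first order conjugations.

\begin{lemma}\label{nonlinear}
Let $v\in B^2$ and $u\in B$ be unitaries.
\pt{(a)} $Wv$ is multiplicative if and only if $d_4(v)d_2(v)d_0(v)=d_1(v)d_3(v)$.
\pt{(b)} $(Wv)^u=W\,d_3(u)^*d_1(u)^*\,v\,d_0(u)d_2(u)$.
\end{lemma}
\pf Put $V=Wv$. Moving the factors $W$ to the left, we get
\[
V_{12}V_{13}V_{23}=W_{12}W_{13}W_{23}\,d_4(v)d_2(v)d_0(v),\qquad V_{23}V_{12}=W_{23}W_{12}\,d_1(v)d_3(v).
\]
Part (b) holds because $d_0(u)d_2(u)=u\otimes u$ and $d_1(u)d_3(u)=W^*(u\otimes u)W$.

\begin{definition}\label{rigid}
(a) $W$ is said to be \emph{rigid} if there are $\varepsilon,C>0$ such that for any multiplicative unitary $V\in B^2$ with $\|V-W\|\leq\varepsilon$, there is a unitary $u$ with $V^u=W$ and $\|u-1\|\leq C\|V-W\|$.
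\pt{(b)} A complex $E^\bullet$ of Banach spaces is said to be \emph{$c$-exact in degree $n$} if for any $x\in E^n$, there is $y\in E^{n-1}$ with $\|y\|\leq c\|x\|$ and $\|x-dy\|\leq c\|dx\|$.
\end{definition}

The passage to the dual $\Sigma W^*\Sigma$ (where $\Sigma$ is the flip) is isometric and respects conjugation, so it preserves rigidity. We will say that a complex arising from one of our constructions is \emph{uniformly exact} if it is $c_n$-exact in every degree $n$, with $c_n$ depending only on $n$ and not on $W$. In all these complexes, $\|d\|\leq n+3$ in degree $n$, and we assume this in the next lemma.

\begin{lemma}\label{exact}
(a) If $ds+sd=\id$ in degree $n$, where the maps $s$ have norm at most $c$, then $E^\bullet$ is $c$-exact in degree $n$.
\pt{(b)} If $H^n(E^\bullet)=(0)$ and $d(E^n)$ is closed, then $E^\bullet$ is $c$-exact in degree $n$ for some $c$.
\pt{(c)} If a closed subcomplex $F^\bullet$ and the quotient $E^\bullet/F^\bullet$ are $c$-exact in degree $n$, then $E^\bullet$ is $c'$-exact in degree $n$, with $c'$ depending only on $c$ and $n$.
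\end{lemma}
\pf Part (a) is clear and part (b) follows from the open mapping theorem. For part (c), use the quotient to write $x=dy+x'+r$ with $x'\in F^n$, $\|y\|\leq2c\|x\|$ and $\|r\|\leq2c\|dx\|$. Then $\|x'\|$ and $\|dx'\|$ are bounded by fixed multiples of $\|x\|$ and $\|dx\|$ respectively. Now apply the hypothesis on $F^\bullet$ to $x'$.

\medskip

Taking $A^\bullet=(0)$ in Proposition \ref{iteration}(a) of the appendix, we obtain the following criterion.

\begin{theorem}\label{criterion}
If $B^\bullet$ is $c$-exact in degree $2$, then $W$ is rigid, with constants depending only on $c$. In particular, $W$ is rigid if $\Hd^2(W)=(0)$ and $d(B^2)$ is closed.
\end{theorem}

\section{Coamenable quantum groups}

In this section, we will express the deformation cohomology of a coamenable quantum group in terms of its Hopf von Neumann algebra. This covers all locally compact groups and all discrete quantum groups.

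\bigskip\noindent
{\bf Notation:} {\em In this section, $(M,\Delta)$ is a coamenable locally compact quantum group (see \cite{KV} and \cite{BT}) acting on the GNS space $H$ of its left Haar weight, and $W\in M\otimes B$ is its multiplicative unitary. We write $M^n=M^{\otimes n}$ and denote the iterated coproduct by $\Delta^{(n)}:M\to M^n$. We put $Z^n=M^n\cap\Delta^{(n)}(M)'$ and $Z^0=\C$.}

\bigskip

Thus $\Delta=\delta|_M$ and $\delta(B)\subseteq M\otimes B$. Since the slices of $U_n=(\Delta^{(n)}\otimes\id)(W)$ generate $\Delta^{(n)}(M)$, we have
\begin{equation}\label{comm}
\Delta^{(n)}(M)'=\{x\in B^n:\theta(x)=x\otimes1\}.
\end{equation}
The spaces $M^n$ form a complex under $\sum_{i=0}^{n+1}(-1)^id_i$. Its cohomology is the natural cohomology $H^n(M;\C)$ of \cite[\S3]{Ng}, with coefficients in the trivial bicomodule.

By \cite[3.1]{BT}, coamenability gives a net of unit vectors $\xi_\lambda$ such that $\|W(\xi_\lambda\otimes\eta)-\xi_\lambda\otimes\eta\|\to0$ for all $\eta\in H$. Hence there is a state $\omega$ on $B$ with
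\begin{equation}\label{counit}
(\omega\otimes\id)(W)=1 .
\end{equation}
Let $s_i$ be the slice by $\omega$ on the $i$-th leg. Although $\omega$ need not be normal, $s_i$ is a well defined unital completely positive map, and it commutes with normal completely positive maps acting on the other legs. The following lemma uses only the pentagon equation and (\ref{counit}).

\begin{lemma}\label{slice}
(a) On $B^n$, we have $s_id_i=\id$ for $1\leq i\leq n+1$, and $s_id_j=d_{j-1}s_i$ for $1\leq i\leq n$ and $j>i$.
\pt{(b)} $E=s_{n+1}\theta$ is a conditional expectation of $B^n$ onto $\{x:\theta(x)=x\otimes1\}$.
\end{lemma}
\pf By (\ref{counit}), $s_i$ sends each unitary $W_{ik}$ to $1$, so these unitaries lie in its multiplicative domain. This gives part (a). Clearly $E(x)=x$ if $\theta(x)=x\otimes1$. For general $x$, put $b=n+1$ and $c=n+2$. By (\ref{pent}),
\[
(\theta\otimes\id)\theta(x)=(U_{n,c}U_{n,b})^*\,x\,U_{n,c}U_{n,b}=W_{cb}\,U_{n,c}^*\,x\,U_{n,c}\,W_{cb}^* ,
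\]
where $x$ acts on the first $n$ legs. Applying $s_c$, we obtain $\theta(E(x))=E(x)\otimes1$.

\begin{theorem}\label{coam}
$Z^\bullet$ is a subcomplex of $M^\bullet$ and $\Hd^n(W)\cong H^n(M^\bullet/Z^\bullet)$ for all $n$. Consequently, there is an exact sequence
\[
\cdots\to H^n(Z^\bullet)\to H^n(M;\C)\to\Hd^n(W)\to H^{n+1}(Z^\bullet)\to H^{n+1}(M;\C)\to\cdots .
\]
If $M^\bullet/Z^\bullet$ is uniformly exact, then so is $B^\bullet$.
\end{theorem}
\pf For $k\leq n$, let $P_k^n=M^k\otimes B^{n-k}$. Every $d_i$ maps $P_k^n$ into $P_k^{n+1}$, and $E$ preserves $P_k^n$. Put $N^0=\C$, $N^n=P^n_{n-1}\cap\Delta^{(n)}(M)'$ and $R^n=M^n+N^n$.

\pt{\emph{Step 1: $N^\bullet\subseteq R^\bullet$ are closed subcomplexes and $R^\bullet/N^\bullet\cong M^\bullet/Z^\bullet$.}}
Let $y\in N^n$. The last two terms of $dy$ cancel by (\ref{comm}). For $i\leq n$, the element $d_i(y)$ lies in $P_n^{n+1}$ and $\theta d_i(y)=d_i(y\otimes1)=d_i(y)\otimes1$. Hence $dy\in N^{n+1}$. If $a\in M^n$, then $\theta(a)\in N^{n+1}$ because $\theta\theta(a)=\theta(a)\otimes1$. So $R^\bullet$ is a subcomplex, and $d$ agrees on $M^n$ with the differential of $M^\bullet$ modulo $N^{n+1}$. Since $M^n\cap N^n=Z^n$, we see that $Z^\bullet$ is a subcomplex of $M^\bullet$ and obtain the required isomorphism. The space $R^n=\{x\in P^n_{n-1}:x-E(x)\in M^n\}$ is closed. The two quotient norms differ by a factor of at most $2$, as $E(a)\in Z^n$ and $\|a-E(a)\|\leq2\|a+y\|$ for $y\in N^n$.

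\pt{\emph{Step 2: $B^\bullet/R^\bullet$ is uniformly exact.}}
Let $Q_k^n=P_k^n$ for $n>k$ and $Q_k^n=R^n$ for $n\leq k$. These are decreasing subcomplexes with $Q_0^\bullet=B^\bullet$ and $Q_n^n=R^n$. By Lemma \ref{exact}, it suffices to find a contracting homotopy of norm at most $1$ for $Q_k^\bullet/Q^\bullet_{k+1}$. This complex vanishes in degrees $n\leq k$. For $n>k$, the maps $d_0,\dots,d_{k+1}$ send $P_k^n$ into $P_{k+1}^{n+1}$, so its differential is induced by $\sum_{j\geq k+2}(-1)^jd_j$. The map $s=(-1)^ks_{k+2}$ passes to the quotient, and Lemma \ref{slice}(a) gives $sd+ds=\id$ in degrees $n\geq k+2$. In degree $k+1$, it gives $sd(x)=x-E(x)$. This is the class of $x$ because $E(x)\in N^{k+1}$.

\pt{\emph{Step 3: $N^\bullet$ is uniformly exact.}}
As $\Delta^{(n)}(x)=U_{n-1}^*(1\otimes\cdots\otimes1\otimes x)U_{n-1}$, the map $\Ad U_{n-1}$ identifies $N^n$ with $M^{n-1}\otimes M'$ for $n\geq 1$. By the formulas in the proof of Lemma \ref{faces}, the differential becomes
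\begin{equation}\label{dprime}
d'y=W_{1,n+1}(1\otimes y)W_{1,n+1}^*+\sum_{i=1}^{n-1}(-1)^i\Delta_i(y)+(-1)^ny_{1,\dots,n-1,n+1},
\end{equation}
where $\Delta_i$ is $\Delta$ on the $i$-th leg. Let $J$ and $\hat J$ be the modular conjugations of $M$ and of its dual. Recall from \cite{KV} that $(\hat J\otimes J)W(\hat J\otimes J)=W^*$ and that $x\mapsto\hat Jx^*\hat J$ is an anti-automorphism of $M$ reversing the coproduct. Thus $\kappa(z)=\hat JJzJ\hat J$ is an isomorphism of $M'$ onto $M$ and
\[
(\id\otimes\kappa)(W(1\otimes z)W^*)=\Delta^{\rm op}(\kappa(z))\qquad(z\in M').
\]
Apply $\kappa$ to the last leg and move this leg to the front. Then $N^n$ becomes $M^n$, with differential $y\mapsto\sum_{i=1}^n(-1)^{i-1}\Delta_i(y)+(-1)^ny\otimes1$. By Lemma \ref{slice}(a), $s_1$ is a contracting homotopy.

The theorem follows from the three steps and Lemma \ref{exact}(c).

\begin{corollary}\label{groups}
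The multiplicative unitaries of the following quantum groups, and of their duals, are rigid with absolute constants $\varepsilon$ and $C$.
\pt{(a)} All locally compact groups.
\pt{(b)} All amenable discrete Kac algebras.
\end{corollary}
\pf By Theorems \ref{criterion} and \ref{coam}, we need only show that $M^\bullet/Z^\bullet$ is uniformly exact.

\pt{(a)} Here $M$ is commutative, so this complex is zero.

\pt{(b)} We have $M=\prod_\alpha\mathcal{L}(H_\alpha)$ and $H=\bigoplus_\alpha H_\alpha\otimes\bar H_\alpha$. Let $H_c$ be the closed span of the vectors corresponding to the identity operators of the $H_\alpha$. Unit vectors in $H_c$ define tracial states on $M$. The space $H_c$ is the GNS space, for the faithful Haar state, of the $C^*$-algebra generated by the characters $\chi_\alpha=({\rm Tr}_\alpha\otimes\id)(W)$. By amenability, $\chi_\alpha\mapsto\dim H_\alpha$ extends to a character of this algebra (see \cite{Ruan}). Being a pure state, it is a weak* limit of vector states given by vectors in $H_c$.

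Let $m\in B^*$ be a cluster point of these vector states. Then $(\id\otimes m)(W)=1$, since each of its components is a contraction of trace $\dim H_\alpha$. Hence $(\id\otimes m)\Delta(x)=m(x)1$. For a Kac algebra, the partial traces of intertwiners are intertwiners. As $m|_M$ is a limit of normal traces, $\id\otimes m$ maps $Z^{n+1}$ into $Z^n$. Up to sign, it is a contracting homotopy of $M^\bullet/Z^\bullet$.

\bigskip

One may prefer to perturb the coproduct rather than $W$. We will now compare the two points of view. By a coproduct we mean a coassociative normal unital $*$-homomorphism, and $M_V$ denotes the von Neumann algebra generated by the slices $(\id\otimes\nu)(V)$ for $\nu\in B_*$. We need two results of Christensen (see \cite{Chr1} and \cite[\S4]{Chr2}). Two injective von Neumann algebras on $H$ whose unit balls are at a small distance $\gamma$ are conjugate by a unitary within $O(\gamma)$ of $1$. Two normal unital $*$-homomorphisms at a small distance $\gamma$, from an injective von Neumann algebra into a von Neumann algebra $\mathcal N$, are conjugate by a unitary of $\mathcal N$ within $O(\gamma)$ of $1$. Note that $M'$, and hence $M$, is injective by Lemma \ref{slice}(b).

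\begin{proposition}\label{coproduct}
The following hold for small $\varepsilon$, with absolute constants.
\pt{(a)} If $V$ is a multiplicative unitary with $\|V-W\|\leq\varepsilon$, there is a unitary $u$ with $\|u-1\|=O(\varepsilon)$ and $M_{V^u}=M$. Thus $V^u$ defines a coproduct on $M$ within $O(\varepsilon)$ of $\Delta$.
\pt{(b)} If $\Delta'$ is a coproduct on $M$ with $\|\Delta'-\Delta\|\leq\varepsilon$, there is a multiplicative unitary $V$ with $\|V-W\|=O(\varepsilon)$, $M_V=M$ and $\Delta'(x)=V^*(1\otimes x)V$.
\end{proposition}
\pf (a) Let $(\pi,\xi)$ be the GNS representation of $\omega$. By the pentagon equation, the contractions $\pi((\id\otimes\nu)(V))$, for normal states $\nu$, form a convex semigroup. By (\ref{counit}), they move $\xi$ by at most $\varepsilon$. The vector of least norm in the closed orbit of $\xi$ is fixed by the semigroup. After normalisation, it gives a state $\omega'$ with $(\omega'\otimes\id)(V)=1$ and $\|\omega'-\omega\|\leq4\varepsilon$. Lemma \ref{slice}(b) now gives conditional expectations of $B$ onto $M_V'$ and $M'$ at distance at most $6\varepsilon$, and the first result of Christensen applies.

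\pt{(b)} By the second result, $\Delta'=\Omega^*\Delta(\cdot)\Omega$ for a unitary $\Omega\in M^2$ within $O(\varepsilon)$ of $1$. Starting from $W\Omega$, we will correct the failure of the pentagon equation.

Let $V\in M\otimes B$ be any unitary implementing $\Delta'$, with $\|V-W\|\leq\eta$ small. By coassociativity, $c=\Delta'_1(V)V_{23}^*V_{13}^*$ lies in $M^2\otimes M'$. Write $c=e^{iy}$ with $\|y\|=O(\eta)$. The equality $\Delta_1'\Delta'_1(V)=\Delta_2'\Delta_1'(V)$ gives
\[
\Delta_1'(c)\,c_{124}=\Delta_2'(c)\,V_{14}c_{234}V_{14}^* .
\]
Since $\|\Delta'-\Delta\|_{\rm cb}\leq2\eta$, it follows that $\|d'y\|=O(\eta\|y\|)$, with $d'$ as in (\ref{dprime}). By Step 3 above, there is a self-adjoint $h\in M\otimes M'$ with $\|h\|\leq\|y\|$ and $\|y-d'h\|=O(\eta\|y\|)$. The unitary $e^{ih}V$ still implements $\Delta'$, and its $c$ is
\[
\Delta_1'(e^{ih})\,c\,V_{13}e^{-ih_{23}}V_{13}^*\,e^{-ih_{13}}=1+i(y-d'h)+O(\eta\|y\|)=1+O(\eta\|y\|).
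\]
Thus one step halves $\|y\|$ and moves $V$ by at most $\|y\|$. We can repeat it indefinitely, with $\eta$ a fixed multiple of $\varepsilon$. The limit $V$ has $c=1$, which is the pentagon equation. Finally, $M_V\subseteq M$, and the two unit balls are at distance less than $1$ by part (a). Hence $M_V=M$.

\section{Deformations of bicrossed products}

In this section, we will find all the multiplicative unitaries near a bicrossed product. We begin with a description of bicrossed products in which the maps $d_i$ become transparent.

\bigskip\noindent
{\bf Notation:} {\em From now on, $G_1,G_2\subseteq G$ is a matched pair in the sense of \cite{BSV}. This means that $G_1$ and $G_2$ are closed subgroups of a second countable locally compact group $G$, with $G_1\cap G_2=\{e\}$ and $G_1G_2$ conull. We put $X=G/G_1$ and $Y=G/G_2$, with their quasi-invariant measure classes.}

\bigskip

The orbit of $(G_1,G_2)$ in $X\times Y$ is free and conull, so $X\times Y\cong G$ as measure $G$-spaces. Let $\tilde A^n$ be the algebra of essentially bounded functions of the \emph{letters}
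\begin{equation}\label{word}
x_0,\ y_1,x_1,\ y_2,x_2,\ \dots,\ y_n,x_n,\ y_{n+1}\qquad(x_i\in X,\ y_i\in Y),
\end{equation}
and let $A^n$ be the subalgebra of $G$-invariant functions. We regard (\ref{word}) as a cyclic word, and say that the letters with index $i$ belong to the \emph{vertex} $i\in\{0,\dots,n+1\}$. For a set $w$ of letters, $A(w)$ denotes the algebra of invariant functions of those letters. If $w$ contains an $x$-letter and a $y$-letter, we can use $G$ to move this pair to the base point. This identifies $A(w)$ with the algebra of all essentially bounded functions of the other letters of $w$, and gives the following \emph{gluing rule}.

\begin{quote}
If $w\cap w'$ contains an $x$-letter and a $y$-letter, then $A(w)$ and $A(w')$ generate $A(w\cup w')$. If it contains nothing else, then $A(w\cup w')\cong A(w)\otimes A(w')$.
\end{quote}

Write $A=A^1=L^\infty(\Omega)$ and $H=L^2(\Omega)$. For $i<j<k$, let $[ijk]\in\Omega$ be the class of $(x_i,y_j,x_j,y_k)$. By the gluing rule, the coordinates $[i-1,i,n+1]$ for $1\leq i\leq n$ identify $A^n$ with $A^{\otimes n}$. In this way, $A^n$ is a maximal abelian subalgebra of $B^n$. For the same reason,
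\[
\tau:([013],[123])\longmapsto([012],[023])
\]
is a non-singular automorphism of $\Omega\times\Omega$. Both $\tau_{12}\tau_{13}\tau_{23}$ and $\tau_{23}\tau_{12}$ send $([014],[124],[234])$ to $([012],[023],[034])$. Therefore the positivity preserving unitary $W_0$ with $W_0^*fW_0=f\circ\tau$ (for $f\in A^2$) is multiplicative.

\begin{definition}
A \emph{cocycle bicrossed product} of the matched pair is a multiplicative unitary of the form $W=W_0v$, where $v$ is a unitary of $A^2$.
\end{definition}

This agrees with the usual notion. Indeed, let $g_{ij}\in G$ correspond to $(x_i,y_j)$ and identify $\Omega$ with $G$ by $[012]\mapsto g_{01}^{-1}g_{12}$. Then $W_0$ is the unitary of \cite[\S3.2]{BSV}. By \cite{BSV} and \cite{VV}, the unitaries just defined are, up to conjugacy, those of the cocycle bicrossed product locally compact quantum groups.

Fix such a $W$. It acts on $A^2$ in the same way as $W_0$. It follows that $d_j(A^n)\subseteq A^{n+1}$ and that, on these algebras, $d_j$ is given by omitting the vertex $j$. (For $j=n+2$, apply $\tau_{n,n+1},\dots,\tau_{1,n+1}$ in this order. The first $n$ coordinates become $[i-1,i,n+1]$ and the last becomes $[0,n+1,n+2]$.) In other words, $d_j$ omits two consecutive letters of the longer word. These are $x_0,y_1$ if $j=0$, they are $x_{n+1},y_{n+2}$ if $j=n+2$, and they are $y_j,x_j$ otherwise.

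The \emph{angle} at a letter $z$ of (\ref{word}) is the algebra $A(z^-,z,z^+)$, where $z^\pm$ are the cyclic neighbours of $z$. For a set $S$ of vertices, let $K^n(S)\subseteq B^n$ be the commutant of the angles at all the letters whose vertex is not in $S$. Let $\partial_j$ be the increasing map from $\{0,\dots,n+1\}$ to $\{0,\dots,n+2\}$ that misses $j$.

\begin{lemma}\label{support}
(a) $K^n(S)=A^n$ if $|S|\leq1$.
\pt{(b)} $d_j(K^n(S))\subseteq K^{n+1}(\partial_jS)$.
\end{lemma}
\pf (a) The letters whose vertex is not in $S$ include $2n$ cyclically consecutive ones. By the gluing rule, their angles generate the maximal abelian algebra $A^n$.

\pt{(b)} Let $e_j$ consist of the two omitted letters and their two neighbours. Then $d_j(B^n)$ commutes with $A(e_j)$. Indeed, for $j=0$ and $j=n+1$, this algebra is $A$ on the first and on the last leg respectively. For $1\leq j\leq n$, it is $W^*(A\otimes1)W$ on the legs $j$ and $j+1$. For $j=n+2$, it is $U_n^*(1\otimes A)U_n$. Now $A(e_j)$ contains the angles at the omitted letters. By the gluing rule, the angle at any other letter lies in the algebra generated by $A(e_j)$ and the image under $d_j$ of the old angle at that letter. The inclusion follows.

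\medskip

The next theorem is the key step. The idea is that an operator which is not a function must involve at least two vertices. The letters between two consecutive such vertices enter only as parameters, and they can be integrated out.

\begin{theorem}\label{diagonal}
For any cocycle bicrossed product $W$, the complex $B^\bullet/A^\bullet$ is uniformly exact. In particular, $\Hd^n(W)\cong H^n(A^\bullet)$ for all $n$.
\end{theorem}
\pf Let $L_m^n$ be the norm closed span of the $K^n(S)$ with $|S|\leq m$. By Lemma \ref{support}, these are increasing subcomplexes, with $L_1^\bullet=A^\bullet$ and $L^n_{n+2}=B^n$. By Lemma \ref{exact}(c), it suffices to show that $L_m^\bullet/L_{m-1}^\bullet$ is uniformly exact for each $m\geq2$.

\pt{\emph{Step 1: separating the sets $S$.}}
Let $I^n(S)$ be the closed span of the $K^n(T)$ with $T\subsetneq S$, and put $\bar K^n(S)=K^n(S)/I^n(S)$. We claim that the summation map
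\begin{equation}\label{sum}
\bigoplus_{|S|=m}\bar K^n(S)\longrightarrow L_m^n/L_{m-1}^n
\end{equation}
(on the $\ell^1$-sum) is an isomorphism, and that its inverse has norm at most $2^{n+2}$.

The angles at the vertices outside $S$ generate an abelian von Neumann algebra. Averaging over its unitary group with an invariant mean gives a conditional expectation $E_S$ of $B^n$ onto $K^n(S)$. Each $K^n(T)$ is a von Neumann algebra containing $A^n$, so it is preserved by $E_S$. Hence $E_S(K^n(T))\subseteq K^n(S\cap T)$. Consequently, if $|S|=m$, then $E_S$ maps both $L_{m-1}^n$ and every $K^n(T)$ with $|T|=m$ and $T\neq S$ into $I^n(S)$. So the maps $E_S$ together induce a left inverse of (\ref{sum}) with the stated bound. Since (\ref{sum}) has dense range, the claim follows. We may therefore work with the left hand side, on which $d_j$ maps $\bar K^n(S)$ to $\bar K^{n+1}(\partial_jS)$.

\pt{\emph{Step 2: reduction to one gap.}}
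Let $p<q$ be the two smallest elements of $S$, and let $r$ be the number of vertices that are not strictly between them. The map $d_j$ preserves $r$ if $p<j\leq q$, and increases it by one otherwise. The conditions $r\geq r_0$ thus define a filtration by subcomplexes, of length at most $n+2$ in degree $n$. By Lemma \ref{exact}(c) again, we need only treat its successive quotients.

Each of these is a finite direct sum of complexes of the following form. Fix $n_0$ and a set $S\subseteq\{0,\dots,n_0+1\}$ whose two smallest elements are $p$ and $p+1$. For $T\subseteq S$, put $T_k=(\partial_{p+1})^kT$. The complex consists of the spaces $\bar K^{n_0+k}(S_k)$ for $k\geq0$, with differential
\begin{equation}\label{gap}
\sum_{j=p+1}^{p+k+1}(-1)^jd_j .
\end{equation}

\pt{\emph{Step 3: the homotopy.}}
Let $\iota_k=(d_{p+1})^k:B^{n_0}\to B^{n_0+k}$. The angles at the $k$ inserted vertices generate
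\[
C_k=A(x_p,y_{p+1},x_{p+1},\dots,y_{p+k},x_{p+k},y_{p+k+1}).
\]
By moving $(x_p,y_{p+k+1})$ to the base point, we identify $C_k$ with $L^\infty((Y\times X)^k)$. Since $\iota_k(B^{n_0})$ is a type I factor, $B^{n_0+k}$ is the tensor product of this factor and its commutant. The commutant contains $C_k$ by Lemma \ref{support}(b). By the gluing rule, $\iota_k(A^{n_0})\otimes C_k=A^{n_0+k}$ is maximal abelian, so $C_k$ is maximal abelian in that commutant. Hence $C_k'=\iota_k(B^{n_0})\otimes C_k$.

The insertion changes only two of the old angles, namely those at $x_p$ and at $y_{p+k+1}$. By the gluing rule, the old and the new angle at either letter generate the same algebra together with $C_k$. Therefore
\begin{equation}\label{split}
K^{n_0+k}(T_k)=\iota_k(K^{n_0}(T))\otimes C_k\cong K^{n_0}(T)\otimes L^\infty((Y\times X)^k)\qquad(T\subseteq S).
\end{equation}
For $p+1\leq j\leq p+k+1$, Lemma \ref{faces} gives $d_j\iota_k=\iota_{k+1}$, and $d_j$ acts on $C_k$ by omitting $(y_j,x_j)$. Under (\ref{split}), the map (\ref{gap}) is thus $(-1)^{p+1}\id\otimes\partial$, where
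\[
(\partial f)(z_0,\dots,z_k)=\sum_{l=0}^k(-1)^lf(z_0,\dots,\widehat{z_l},\dots,z_k)\qquad(z_l\in Y\times X).
\]
Let $\sigma$ integrate the first variable against a fixed probability measure in the class of $Y\times X$. Then $\sigma\partial+\partial\sigma=\id$, and this includes $k=0$. The contraction $\id\otimes\sigma$ preserves the spaces (\ref{split}) for all $T\subseteq S$ simultaneously. Up to sign, it therefore induces a contracting homotopy on the spaces $\bar K^{n_0+k}(S_k)$, of norm at most $1$. This completes the proof.

\medskip

We can now prove the main result. A \emph{real cocycle} will mean a real function $a\in A^2$ with $da=0$.

\begin{theorem}\label{main}
There are absolute constants $\varepsilon,C>0$ such that the following hold for every cocycle bicrossed product $W$ of every matched pair.
\pt{(a)} If $V\in B^2$ is any multiplicative unitary with $\|V-W\|\leq\varepsilon$, then there are a unitary $u$ and a real cocycle $a$ such that
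\[
V^u=We^{ia},\qquad \|u-1\|\leq C\|V-W\|,\qquad\|a\|\leq C\|V-W\|.
\]
\pt{(b)} The class of $a$ in $\Hd^2(W)$ depends only on $V$, and two unitaries with the same class are conjugate. The class of every real cocycle of norm at most $\varepsilon$ occurs.
\pt{(c)} The norm connected component of $W$ in the set of all multiplicative unitaries in $B^2$ consists exactly of the conjugates of the unitaries $We^{ia}$, where $a$ runs over all real cocycles.
\pt{(d)} $W$ is rigid if and only if $\Hd^2(W)=(0)$.
\end{theorem}
\pf The algebras $A^n$ are commutative. So Lemma \ref{nonlinear} shows, for real $a\in A^2$ and $h\in A^1$, that $We^{ia}$ is multiplicative if and only if $e^{i\,da}=1$, and that
\begin{equation}\label{gauge}
(We^{ia})^{e^{ih}}=We^{i(a+dh)}.
\end{equation}

\pt{(a)} Theorem \ref{diagonal} and Proposition \ref{iteration}(a) give $u$ and a real $a\in A^2$ with the stated bounds. We may assume $C\geq2$. If $\varepsilon$ is small, then $\|da\|<2\pi$, and hence $da=0$.

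\pt{(b)} If $(u',a')$ is another choice, then $We^{ia'}$ is the conjugate of $We^{ia}$ by $u^*u'=e^{ih}$, where $\|h\|=O(\varepsilon)$. After decreasing $\varepsilon$, Proposition \ref{iteration}(b) gives $h\in A^1$. So $a'=a+dh$ by (\ref{gauge}). The second assertion also follows from (\ref{gauge}). For the third, take $V=We^{ia}$ and $u=1$.

\pt{(c)} The set $\mathcal O$ described in the statement is path connected, since the unitary group of $H$ is. Each $We^{ia}$ is itself a cocycle bicrossed product, and the real cocycles are the same for all of them. By part (a), any multiplicative unitary within $\varepsilon$ of a point of $\mathcal O$ belongs to $\mathcal O$. So $\mathcal O$ is open and closed.

\pt{(d)} Suppose that $\Hd^2(W)=(0)$. By Theorem \ref{diagonal} and the open mapping theorem, the cocycle $a$ in part (a) is $dh$ for a real $h\in A^1$ with $\|h\|$ at most a fixed multiple of $\|a\|$. The conjugate of $V$ by $ue^{-ih}$ is then $W$. Conversely, suppose that $W$ is rigid and let $a$ be a real cocycle. For small $t>0$, the unitary $We^{ita}$ is conjugate to $W$ by a unitary close to $1$. As in part (b), $ta$ is a coboundary. Taking real and imaginary parts, we get $H^2(A^\bullet)=(0)$.

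\medskip

Combining this with Proposition \ref{coproduct}(b), we get a statement about Hopf von Neumann algebras.

\begin{corollary}
Let $(M,\Delta)$ be a coamenable cocycle bicrossed product quantum group. Any coproduct on $M$ within an absolute distance of $\Delta$ makes $M$ isomorphic to a cocycle bicrossed product of the same matched pair. In particular, it has Haar weights.
\end{corollary}

\section{Deformation cohomology and bounded cohomology}

In this section, we will compute $H^n(A^\bullet)$ and give examples.

\bigskip\noindent
{\bf Notation:} {\em $H_b^n(G;E)$ is the continuous bounded cohomology of $G$ with coefficients in $E$, and $H_b^n(G)=H_b^n(G;\C)$. All modules are duals of separable continuous isometric Banach $G$-modules.}

\bigskip

We need three facts from \cite{Mon}. A short exact sequence of such modules, with weak*-continuous maps, gives a long exact sequence (\cite[\S8.2]{Mon}). For a closed subgroup $K$, we have $H_b^n(G;L^\infty(G/K))\cong H_b^n(K)$, and the inclusion of the constants induces the restriction map (\cite[\S10.1]{Mon}). Finally, $H^n_b(G;L^\infty(G^k))=(0)$ for $n,k\geq1$.

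The spaces $\tilde A^n\cong L^\infty(G^{n+1})$, for $n\geq0$, form a complex under the alternating sum of the omissions of a vertex. Let $D=L^\infty(X)+L^\infty(Y)\subseteq L^\infty(X\times Y)$.

\begin{lemma}\label{band}
The complex $\tilde A^\bullet$ is exact except in degree $1$. The map $f\mapsto f(x_1,y_1)$ induces an isomorphism of $G$-modules from $L^\infty(X\times Y)/D$ onto $H^1(\tilde A^\bullet)$.
\end{lemma}
\pf Fix probability measures in the classes of $X$ and $Y$. Any element of $\tilde A^n$ is uniquely a finite sum of functions which, in each letter, are either constant or of mean zero. For such a function, call a vertex \emph{occupied} if it has a letter of the second kind. Its type is $x$, $y$ or $xy$, according to which of its letters are of that kind. The differential preserves the sequence of types of the occupied vertices, so the complex is a direct sum over these sequences.

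The unoccupied vertices fall into gaps. In a gap of length $k$, the $k+1$ possible insertions add up to $\pm1$ if $k$ is even and to $0$ if $k$ is odd. Let $\Lambda_l$ be the complex with a copy of $\C$ in each degree $k\geq l$ and with these differentials. Then $\Lambda_0$ and $\Lambda_2$ are exact, while the cohomology of $\Lambda_1$ is $\C$, in degree $1$.

The summand of the empty sequence is $\Lambda_2$. Any other summand is the tensor product of a fixed function space with one complex for each gap. A gap between occupied vertices contributes $\Lambda_0$. The first vertex has no $y$-letter, so the initial gap contributes $\Lambda_0$ if the first type is $x$, and $\Lambda_1$ otherwise. Similarly, the final gap contributes $\Lambda_0$ if the last type is $y$, and $\Lambda_1$ otherwise. Hence the only sequence with non-zero cohomology is the one-term sequence $(xy)$, and both of its gaps must have length $1$. The cohomology is therefore represented by the functions of $(x_1,y_1)$ with mean zero in each variable, and these form a complement of $D$. The elements of $D$ give cocycles lying in exact summands, so they give coboundaries.

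\begin{theorem}\label{kac}
For any cocycle bicrossed product $W$ and any $n\geq2$, we have $\Hd^n(W)\cong H_b^n(G;D)$. There is an exact sequence, starting at $n=2$,
\[
H_b^n(G)\to H_b^n(G_1)\oplus H_b^n(G_2)\to\Hd^n(W)\to H_b^{n+1}(G)\to H_b^{n+1}(G_1)\oplus H_b^{n+1}(G_2)\to\cdots
\]
in which the maps out of $H_b^\bullet(G)$ are the restrictions.
\end{theorem}
\pf Let $\tilde Z^n\subseteq\tilde A^n$ be the space of cocycles and let $F=L^\infty(X\times Y)/D$. By Lemma \ref{band}, we have exact sequences
\begin{gather*}
0\to\tilde Z^k\to\tilde A^k\to\tilde Z^{k+1}\to0\quad(k\geq1),\\
0\to\tilde A^0\to\tilde Z^1\to F\to0,\qquad0\to D\to L^\infty(X\times Y)\to F\to0 .
\end{gather*}
The decomposition in the proof of that lemma is given by normal projections, so the subspaces are weak*-closed and the maps are weak*-continuous. Theorem \ref{diagonal} and the long exact sequences now give, for $n\geq2$,
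\[
\Hd^n(W)\cong H^n(A^\bullet)\cong H_b^1(G;\tilde Z^{n-1})\cong H_b^{n-1}(G;\tilde Z^1)\cong H_b^{n-1}(G;F)\cong H_b^n(G;D).
\]
The required sequence is that of $0\to\C\to L^\infty(X)\oplus L^\infty(Y)\to D\to0$.

\medskip

Thus $H^2_b(G;D)$ plays the role of the third bounded cohomology of $G$ relative to $G_1$ and $G_2$. Together with Theorem \ref{main}(d), this gives the following.

\begin{corollary}\label{iff}
A cocycle bicrossed product is rigid if and only if the restriction $H_b^n(G)\to H_b^n(G_1)\oplus H_b^n(G_2)$ is surjective for $n=2$ and injective for $n=3$. If $G_1$ and $G_2$ are amenable, then $\Hd^2(W)\cong H_b^3(G)$.
\end{corollary}

\begin{example}
(a) Let $G=SL_2(\R)$, let $G_1$ be the upper unipotent subgroup and let $G_2$ be the lower triangular subgroup. Since $H_b^3(G)=(0)$ (see \cite{BM}), all the cocycle bicrossed products of this pair are rigid.
\pt{(b)} Let $G_2$ be the free group on $g$ and $h$, let $G_1=\Z/2\Z$ act by exchanging them, and let $G=G_2\rtimes G_1$. The bicrossed product is a discrete Kac algebra. Restriction identifies $H^n_b(G)$ with the invariant part of $H^n_b(G_2)$, so $\Hd^2(W)$ is the anti-invariant part of $H_b^2(G_2)$. This space is infinite dimensional. Indeed, following \cite{Rol}, a bounded odd function $f$ on $\Z$ gives the anti-invariant quasimorphism $g^{k_1}h^{l_1}g^{k_2}\cdots\mapsto\sum f(k_i)-\sum f(l_i)$. Evaluation on the powers of $g$, $h$ and $g^kh^{-k}$ shows that it is at bounded distance from a homomorphism only if $f=0$. Hence amenability cannot be dropped in Corollary \ref{groups}(b), although it is not needed for groups.
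\end{example}

A failure of rigidity does not by itself say that the nearby quantum groups are non-isomorphic. We will now show that they can be. Let $G=SL_2(\C)$, again with the upper unipotent subgroup $G_1$ and the lower triangular subgroup $G_2$. Then $X=\C^2\setminus\{0\}$ and $Y=\mathbb{P}^1(\C)$. As $G_1$ and $G_2$ are amenable, so are the cocycle bicrossed products and their duals (see \cite{DQV}). Let $\vol$ be the signed volume of an ideal tetrahedron in hyperbolic $3$-space. It is a bounded $G$-invariant cocycle on $Y^4$. By a theorem of Bloch, $H^3_b(G)$ is one dimensional (see \cite{Blo} and \cite{BM}). Writing $\bar x\in Y$ for the line through $x\in X$, we put
\[
a=\vol(\bar x_0,y_1,y_2,y_3)+\vol(y_1,\bar x_1,y_2,y_3)\in A^2,\qquad W_t=W_0e^{ita}\quad(t\in\R).
\]

\begin{theorem}\label{volume}
(a) The $W_t$ are multiplicative unitaries depending norm continuously on $t$. Their conjugates form a connected component of the set of all multiplicative unitaries in $B^2$.
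\pt{(b)} If $W_s$ and $W_t$ are conjugate by any unitary, then $|s|=|t|$. In particular, the locally compact quantum groups with $t\geq0$ are pairwise non-isomorphic.
\end{theorem}
\pf (a) By adding the letters $y_0$ and $x_{n+1}$, we regard invariant functions of (\ref{word}) as invariant functions on $(Y\times X)^{n+2}\cong G^{n+2}$. These are homogeneous $(n+1)$-cochains for the measurable cohomology $H^\bullet_m$ of Moore \cite{Moo}, and the differentials agree. The cocycle identity of $\vol$ at $(y_0,\bar x_0,y_1,y_2,y_3)$ gives
\[
a=\vol(y_0,y_1,y_2,y_3)+d\big(\vol(y_0,\bar x_0,y_1,y_2)\big).
\]
So $a$ is a real cocycle and represents the volume class, which is non-zero in $H_m^3(G;\R)$. By \cite{Wig}, $H^3_m(G;\Z)\cong H^3(BG;\Z)=(0)$. Hence $H^3_m(G;\R)\to H_m^3(G;\mathbb{T})$ is injective, and we conclude that
\begin{equation}\label{period}
\mbox{$e^{ita}$ is the coboundary of a unitary of $A$ only if $t=0$.}
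\end{equation}
In particular, the class of $a$ is non-zero in $H^2(A^\bullet)$, which is one dimensional by Corollary \ref{iff}. The assertion now follows from Theorem \ref{main}(c) and (\ref{gauge}).

\pt{(b)} We first recover $A$ from $W_t$. Put $A_l=A(x_0,y_1,x_1)$ and $A_r=A(x_1,y_2,x_0)$. These two algebras generate $A$, because $G$ acts simply transitively on the bases $(x_0,x_1)$ of a given determinant. Let $N_t$ be the algebra of all $z\in B$ such that $z\otimes1$ commutes with $W_t$, that is, $d_2(z)=d_3(z)$. Clearly $A_l\subseteq N_t$. If $z\in N_t$, then $d_2(z)$ commutes with both $A(e_2)$ and $A(e_3)$ (see the proof of Lemma \ref{support}). By the gluing rule, these generate $A(x_0,x_1,y_2,x_2,y_3)$, which contains $d_2(A_r)$. So $A_r\subseteq N_t'$. It follows that the centre of $N_t$ commutes with $A$ and is therefore contained in $A$. It also contains $A_l\cap A_r$, and in particular the function $z_0=\exp(i\,{\rm Re}\det(x_0,x_1))$.

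Let $\mathcal D_t\subseteq A$ be the von Neumann algebra generated by the slices
\[
(\id\otimes\nu)(W_t^*(1\otimes z)W_t)\qquad\mbox{and}\qquad(\nu\otimes\id)(W_t(1\otimes z)W_t^*),
\]
where $\nu\in B_*$ and $z$ is in the centre of $N_t$. Take $z=z_0$. The first operator is $\exp(i\,{\rm Re}\det(x_0,x_2))$, written in the coordinates $[013]$ and $[123]$. Move $(x_1,y_3)$ to the base point. The slices are then the Fourier transforms, in the variable $x_0$, of all integrable functions of $x_2\in\C^2$. They generate $A_r$. The second operator is $\exp(i\,{\rm Re}\det(x_1,x_2))$, written in the coordinates $[012]$ and $[023]$. Moving $(x_0,y_2)$ to the base point, we see in the same way that its slices generate $A_l$. Hence $\mathcal D_t=A$.

Now suppose that $W_t^u=W_s$. The construction of $\mathcal D_t$ shows that $u$ normalises $A$. Write $u=vu_\alpha$, where $v\in A$ and $u_\alpha$ is the positivity preserving unitary implementing an automorphism $\alpha$ of $A$. Since $\Ad u^{\otimes n}$ intertwines the maps $d_i$ of $W_s$ with those of $W_t$, the tensor powers of $\alpha$ form an isometric automorphism of the complex $A^\bullet$ that preserves real functions. As $H^2(A^\bullet)$ is one dimensional, $d(A^1)$ is closed and the quotient seminorm is a norm. Therefore $\alpha(a)=\pm a+dh$ for some real $h\in A$.

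The unitaries $(u_\alpha\otimes u_\alpha)W_0(u_\alpha\otimes u_\alpha)^*$ and $W_0$ both preserve positivity and induce the same automorphism of $A^2$, so they are equal. Hence $W_t^v=W_0e^{is\alpha(a)}$. By Lemma \ref{nonlinear}(b), $e^{i(t\mp s)a}$ is the coboundary of $v^*e^{ish}$, and (\ref{period}) gives $t=\pm s$. The last assertion follows because isomorphic quantum groups have conjugate multiplicative unitaries.

\bigskip

The two computations of $\Hd^n(W)$ in this paper use different mechanisms, and neither applies to an arbitrary locally compact quantum group. We therefore leave the following question open: \emph{is the rigidity of a locally compact quantum group always equivalent to the vanishing of $\Hd^2(W)$?}

\appendix

\section{From exactness to perturbations}

\noindent
{\bf Notation:} {\em In this appendix, $W$ is an arbitrary multiplicative unitary and $A^n\subseteq B^n$ are $C^*$-subalgebras (possibly zero) with $d_i(A^n)\subseteq A^{n+1}$ for all $i$. For $x\in B^n$, we write $q(x)$ for the distance from $x$ to $A^n$.}

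\begin{proposition}\label{iteration}
For any $c>0$, there are $\varepsilon,C>0$, depending only on $c$, with the following properties.
\pt{(a)} Suppose that $B^\bullet/A^\bullet$ is $c$-exact in degree $2$. If $V$ is a multiplicative unitary with $\|V-W\|\leq\varepsilon$, then $V^u=We^{ia}$ for a unitary $u$ and a self-adjoint $a\in A^2$, with $\|u-1\|$ and $\|a\|$ at most $C\|V-W\|$.
\pt{(b)} Suppose that $A^0=\C$ and that $B^\bullet/A^\bullet$ is $c$-exact in degree $1$. Let $a,a'\in A^2$ and $h\in B$ be self-adjoint and of norm at most $\varepsilon$. If $(We^{ia})^{e^{ih}}=We^{ia'}$, then $h\in A^1$.
\end{proposition}
\pf Let $\Phi$ be a fixed power series in finitely many non-commuting variables, absolutely convergent near $0$ and with no terms of degree less than $2$. For a small tuple $t=(t_i)$ in $B^n$, we have
\[
q(\Phi(t))=O\big(\max_i\|t_i\|\cdot\max_iq(t_i)\big).
\]
Indeed, choose $t_i'\in A^n$ with $\|t_i-t_i'\|\leq2q(t_i)$. Then $\Phi(t')\in A^n$, and $\Phi(t)-\Phi(t')$ can be estimated term by term.

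For small self-adjoint $z\in B^2$ and $h\in B$, define $z^h$ by $(We^{iz})^{e^{ih}}=We^{iz^h}$, using the principal logarithm. We expand the two formulas of Lemma \ref{nonlinear} in power series and note that $q(d_ix)\leq q(x)$. This gives an absolute constant $K$ such that
\begin{gather}
q(dz)\leq K\|z\|\,q(z)\qquad\mbox{if $We^{iz}$ is multiplicative},\label{A1}\\
q(z^h-z-dh)\leq K(\|z\|+\|h\|)(q(z)+q(h)),\qquad\|z^h-z\|\leq K\|h\|.\label{A2}
\end{gather}

\pt{(a)} Suppose that $We^{iz}$ is multiplicative and $z$ is small. By exactness, there is $h\in B$ with $\|h\|\leq2c\,q(z)$ and $q(z+dh)\leq c\,q(dz)$. Taking the real part, we may assume that $h$ is self-adjoint. By (\ref{A1}) and (\ref{A2}), there is $K'$, depending only on $c$, such that
\[
q(z^h)\leq K'\|z\|\,q(z),\qquad\|z^h-z\|\leq K'q(z).
\]
Write $V=We^{iz_0}$ and repeat this step to obtain $h_k$ and $z_{k+1}=z_k^{h_k}$. If $\varepsilon$ is small enough, induction gives $q(z_k)\leq2^{-k}\|z_0\|$ and $\|z_k\|\leq(1+2K')\|z_0\|$ for all $k$. So $z_k$ converges to some $a\in A^2$. The product $u=e^{ih_0}e^{ih_1}\cdots$ converges, with $\|u-1\|\leq4c\|z_0\|$, and $V^u=We^{ia}$.

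\pt{(b)} The quotient complex vanishes in degree $0$, so $q(h)\leq c\,q(dh)$. Since $a^h=a'$ and $q(a)=q(a')=0$, the estimate (\ref{A2}) gives $q(dh)\leq2K\varepsilon\,q(h)$. Hence $q(h)=0$ if $2Kc\,\varepsilon<1$.

\end{document}
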